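# The algebraicity form of Stark's conjecture for ring class characters of CM fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be any CM field and $\chi$ a ring class character of $K$. We prove that the leading term of $L(s,\chi)$ at $s=0$ is an algebraic multiple of the Stark regulator. The order of vanishing is $[K:\mathbb Q]/2$, so it can be arbitrarily large. The proof computes the periods of weight one theta series in the coherent cohomology of Hilbert modular varieties, using cycles on larger orthogonal Shimura varieties.

## 1. Introduction

Let $F$ be a totally real field of degree $g$, with set of real embeddings $\Sigma$, and let $K/F$ be a CM quadratic extension. A *ring class character* is a finite order character $\chi$ of $\mathbb A_K^\times/K^\times\mathbb A_F^\times$. Suppose $\chi\ne1$, and let $H/K$ be the cyclic extension it cuts out. Then $L(s,\chi)$ vanishes to order $g$ at $s=0$. Write $L^*(0,\chi)$ for its leading coefficient.

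The $\chi$-eigenspace $U_\chi$ of $\mathcal O_H^\times\otimes\overline{\mathbb Q}$ has dimension $g$. For each $\tau\in\Sigma$, fix an extension $\iota_\tau:\overline F\to\mathbb C$ of $\tau$ and put $\log_\tau(u\otimes c)=c\log|\iota_\tau u|$. For a basis $u_1,\dots,u_g$ of $U_\chi$, the Stark regulator is
$$R(\chi)=\det(\log_\tau u_m)_{\tau,m}.$$
It is nonzero, and its class modulo $\overline{\mathbb Q}^\times$ is independent of the choices.

**Theorem A.** *For every CM field $K$ and every nontrivial ring class character $\chi$ of $K$,*
$$L^*(0,\chi)\in\overline{\mathbb Q}^\times R(\chi).$$
*Equivalently, $L(1,\chi)\in\overline{\mathbb Q}^\times\pi^gR(\chi)$.*

This is the algebraicity conjectured by Stark [St]. There is no restriction on the degree of $K$, or on the order or conductor of $\chi$. It follows that the same algebraicity holds for every Artin representation of $\mathrm{Gal}(H'/F)$, where $H'$ is any ring class field of $K$. Indeed, the irreducible ones have order at most two or are induced from some $\chi$.

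Tate's formulation [Ta] asks in addition that the algebraic factor be Galois equivariant in $\chi$. We do not prove that refinement.

### Previous results

The conjecture is known for:

- rational-valued characters (Stark [St]; see [Ta, Ch. II]);
- characters with $L(0,\chi)\neq0$ (Siegel and Klingen);
- abelian characters of $\mathbb Q$ and of imaginary quadratic fields [St].

It is stable under sums and induction. Recently, Radchenko and Wheeler [RW] proved the algebraicity part of Stark's conjectures for real quadratic fields, and R. Zhang [Zh] treated cyclotomic extensions of complex cubic fields. These two results concern simple zeros. To our knowledge, Theorem A was open for every $g\ge2$, apart from characters that reduce formally to the known cases.

Horawa [Ho], extending conjectures of Harris, Prasanna and Venkatesh, predicted that the coherent periods of a weight one Hilbert modular form are given by logarithms of units. His theoretical evidence for non-rational forms assumes Stark's conjecture. Theorem 3.1 below proves the degree one prediction for the forms attached to $\chi$, up to algebraic rescaling of each class, when $g\geq3$ and $\chi^2\ne1$. A mod $p$ analogue over $\mathbb Q$ is treated in [DHRV].

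### Method

Like Ichino and Prasanna [IP], we use theta lifts and a seesaw to compute periods. They meet a Shimura variety that is a finite set and so carries no useful cycles. They pass through a seesaw to a larger group, where a variant of the Kudla–Millson form turns a theta lift from $\mathrm{GSO}(2)$ into a cohomology class. The price is an auxiliary factor, which must be kept nonzero.

Our $\chi$ also lives on the finite Shimura set of $\mathrm{SO}(2)$. We enlarge a quadratic space $V$ to $V\perp P$, with $P$ totally positive. The seesaw factor is then a theta series of $P$. We choose finitely many such factors without common zeros, divide by them, and glue. This is done twice.

1. Enlarging $\mathrm{SO}(2)$ to $\mathrm{SO}(3)$ expresses the periods in $H^1$ as logarithms of units (§3).
2. Enlarging $\mathrm{SO}(2,2)$ to $\mathrm{SO}(n,2)$, with a coherent variant of the Kudla–Millson form, shows that the periods are multiplicative in the cohomological degree (§§4–5).

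Several ideas are borrowed. Adding a definite lattice is Borcherds' embedding trick [Bo]. Over $\mathbb Q$, the link between weight one forms and CM values of Borcherds products is due to Viazovska [Vi], Duke–Li [DL] and Ehlen [Eh]; see [Li] for related work over totally real fields. Periods defined by coherent cohomology go back to Harris [Ha2].

**Conventions.** In §§2–5 we assume $g\ge3$ and $\chi^2\ne1$. We write $a\sim b$ for equality in the uniquely divisible group $\mathbb C^\times/\overline{\mathbb Q}^\times$. The finite adeles of $F$ are denoted $\mathbb A_f$. Quadratic and bilinear forms are related by $(x,x)=2Q(x)$. We put $e(t\zeta)=\exp(2\pi i\sum_\tau t_\tau\zeta_\tau)$, and use the same notation at a single place.

## 2. Weight one forms and their periods

### 2.1. Coherent cohomology

We use the following comparison theorem. It combines the higher Koecher principle [La, §4.2] with [Ht, Ch. VI, Theorem 2.1].

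**(K)** *Let $Z$ be a locally symmetric variety of neat level whose Baily–Borel boundary has codimension $c$, and let $\mathcal F$ be an automorphic bundle. For $q\le c-2$, the maps*
$$H^q(Z^{\rm tor},\mathcal F^{\rm can})\to H^q(Z,\mathcal F)\to H^q(Z^{\rm an},\mathcal F)$$
*are isomorphisms.*

For $I\subset\Sigma$, let $\mathfrak h_I$ be the component of $(\mathbb C\smallsetminus\mathbb R)^\Sigma$ on which $\operatorname{Im}\zeta_\tau<0$ exactly for $\tau\in I$. Put $\mathfrak h=\mathfrak h_\emptyset$. For $z\in\mathfrak h$, with imaginary part $y$, let $z^I\in\mathfrak h_I$ be obtained by conjugating the coordinates in $I$.

Let $X=\Gamma\backslash\mathfrak h$, where $\Gamma\subset\mathrm{SL}_2(F)$ is a neat congruence subgroup that we shrink when necessary. Let $\mathcal W$ be the line bundle of parallel weight one. The tower of pairs $(X,\mathcal W)$, with its action of $\mathrm{GL}_2(F)^+$, is defined over $\overline{\mathbb Q}$. The $\overline{\mathbb Q}$-sections of $\mathcal W^k$ are the modular forms with algebraic Fourier coefficients, which we call *algebraic*. For $j\le g-2$, put
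$$\mathbf H^j=\varinjlim_\Gamma H^j(X,\mathcal W).$$
This is an admissible representation of $\mathrm{SL}_2(\mathbb A_f)$ with a $\overline{\mathbb Q}$-structure. Statement (K) applies to it with $c=g$.

A function $h$ of weight one on $\mathfrak h_I$ defines a $\mathcal W$-valued form
$$\omega(h)=h(z^I)\bigwedge_{\tau\in I}\frac{d\bar z_\tau}{y_\tau},$$
which is $\bar\partial$-closed when $h$ is holomorphic. The Petersson product $(h,h')$ is the average over $X$ of $h\overline{h'}\prod_\tau y_\tau$ for the hyperbolic measure.

Put $E_1(r)=\int_1^\infty e^{-rs}\,ds/s$. In one variable, for $t<0$,
$$\bar\partial\big(E_1(4\pi|t|y)\,e(tz)\big)=-\tfrac i2\,e(t\bar z)\,\frac{d\bar z}{y}.\tag{2.1}$$

**Lemma 2.1.** *Let $h$ be a holomorphic weight one cusp form on $\mathfrak h_I$, with $I\neq\Sigma$. On closed forms $\alpha=\sum_{|J|=|I|}\omega(\alpha_J)$ of moderate growth, the functional $\alpha\mapsto(\alpha_I,h)$ is integration against a closed compactly supported form. The same holds on $X^3$ for a product of three such cusp forms, using the product of the three compactly supported forms.*

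*Proof.* Up to a constant, the functional is integration against the closed form
$$\eta=\overline{h(z^I)}\bigwedge_{\tau}dz_\tau\wedge\bigwedge_{\tau\notin I}\frac{d\bar z_\tau}{y_\tau}.$$
Choose $\tau\notin I$. Near each cusp, apply (2.1) in the variable $z_\tau$ to each term of the Fourier expansion. This gives a rapidly decreasing primitive $\beta$ of $\eta$, invariant under the stabilizer of the cusp.

If $\varrho$ is a cutoff equal to $1$ near the cusps, then $\eta-\bar\partial(\varrho\beta)$ has compact support. By Stokes' theorem it defines the same functional. On $X^3$, make this replacement one factor at a time. ∎

### 2.2. The theta series of $\chi$

For $n\in F^\times$, let $N_n=(K,\,n\mathrm N_{K/F})$, and let $I(n)$ be the set of places where $n<0$. The torus $T=K^\times/F^\times$ acts on $N_n$ by $s\cdot x=(s/\bar s)x$. This identifies it with $\mathrm{SO}(N_n)$. For $\varphi\in C_c^\infty(N_n\otimes\mathbb A_f)$ and $\zeta\in\mathfrak h_{I(n)}$, put
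$$\theta_n(\varphi)(\zeta)=\int_{T(F)\backslash T(\mathbb A_f)}\chi(s)\sum_{x\in N_n}\varphi(s^{-1}\cdot x)\,e(Q(x)\zeta)\,ds.$$
The measure has mass one, so the integral is a finite average.

Let $\mathcal S_n$ be the space of these weight one cusp forms. Put $\mathcal S=\bigoplus_n\mathcal S_n$, with $n$ running over $F^\times/\mathrm N K^\times$. For $\alpha\in F^\times$, the operator $R_\alpha h(\zeta)=h(\alpha\zeta)$ maps $\mathcal S_n$ to $\mathcal S_{\alpha n}$. It conjugates the action of $\mathrm{SL}_2$ by $\operatorname{diag}(\alpha,1)$.

These forms belong to the $L$-packet of $\mathrm{SL}_2$ with parameter $\operatorname{Ind}_K^F\chi\oplus\eta_{K/F}$. Since $\chi^2\ne1$, the packet is endoscopic for $K$ and for no other quadratic extension. We use the following standard description of it ([ST], [LL], [Ra]; see [Sh] for rationality).

**(P1)** $\mathcal S$ consists of all weight one forms in the automorphic members of this packet. It is a direct sum of irreducible $\mathrm{SL}_2(\mathbb A_f)$-modules, which we call *constituents*. Each has multiplicity one among the cusp forms on its component $\mathfrak h_I$. The $R_\alpha$ permute the constituents transitively.

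**(P2)** $\theta_n$ identifies $\mathcal S_n$ with the largest quotient of $C_c^\infty(N_n\otimes\mathbb A_f)$ on which $T(\mathbb A_f)$ acts by $\chi^{-1}$.

**(P3)** The algebraic forms give a $\overline{\mathbb Q}$-structure on each constituent. They are preserved by $\mathrm{SL}_2(F)$, by the $R_\alpha$, and by $h\mapsto h^*$, where $h^*(\zeta)=\overline{h(\bar\zeta)}$.

Suppose $|I|\equiv|I(n)|\pmod2$. By class field theory there is $n'$ with $I(n')=I$ and $N_{n'}\otimes\mathbb A_f\simeq N_n\otimes\mathbb A_f$. By (P2), every isomorphism class occurring in $\mathcal S_n$ therefore also occurs on $\mathfrak h_I$.

The abelian group $F^\times$ acts transitively on the isomorphism classes, so they all have the same stabilizer $\Delta$. The preceding paragraph and (P1) give:

**(P4)** Every sign pattern with an even number of minus signs is attained by an element of $\Delta$.

By Schur's lemma and transitivity, there is a single number $\Omega>0$ such that $(h,h')\in\overline{\mathbb Q}\,\Omega$ for all algebraic $h,h'\in\mathcal S$ on the same component. The Rankin–Selberg formula [Sh, §4] expresses the norm of a newform through its adjoint $L$-value, here $L(1,\chi)L(1,\eta_{K/F})$. With the functional equation, this gives
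$$\Omega\sim C_K\,L^*(0,\chi),\tag{2.2}$$
where $C_K\ne0$ depends only on $K$.

### 2.3. Periods

Let $\sigma$ be an isomorphism class of constituents occurring on the $\mathfrak h_I$ with $|I|=j\le g-2$. Fix a $\overline{\mathbb Q}$-model of $\sigma$. For each such $I$, fix an embedding $\epsilon_I$ of $\sigma$ into the forms on $\mathfrak h_I$ that respects the $\overline{\mathbb Q}$-structures. It is unique up to $\overline{\mathbb Q}^\times$.

By (K) and Su's theorem [Su], $\mathbf H^j$ is the relative Lie algebra cohomology of the space of automorphic forms; see [Ho, §4] for this case. The cuspidal part is represented by the harmonic forms $\omega(h)$. The Eisenstein part has no subquotient $\sigma$, because the parameter above is not a sum of characters. Hence
$$\mathbf H^j=(\sigma\otimes M_j)\oplus\mathbf H',\qquad M_j=\operatorname{Hom}(\sigma,\mathbf H^j),\tag{2.3}$$
where $\mathbf H'$ has no subquotient $\sigma$. This decomposition is canonical, so it is defined over $\overline{\mathbb Q}$.

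The maps $\omega_I=[\omega\circ\epsilon_I]$, for $|I|=j$, form a basis of $M_j$. By Lemma 2.1, the projection to $\sigma\otimes M_j$ is computed by Petersson products with the spaces $\epsilon_I(\sigma)$.

Choose a $\overline{\mathbb Q}$-rational basis $(e_m)$ of $M_j$, and write $\omega_I=\sum_mp_{I,m}e_m$. Define
$$\delta_j=\det(p_{I,m})^{1/\binom gj}\in\mathbb C^\times/\overline{\mathbb Q}^\times .$$
This does not depend on $\sigma$. Indeed, two constituents on the same $\mathfrak h_I$ differ by some $R_\alpha$ with $\alpha$ totally positive, and this operator preserves both $\overline{\mathbb Q}$-structures. Clearly $\delta_0\sim1$.

### 2.4. The auxiliary factors

**Lemma 2.2.** *Let $P$ be a totally positive quadratic line over $F$, let $\mathfrak p$ be a prime of $F$, and let $O\subset P_{\mathfrak p}$ be a nonempty open set. There is a finite family $(\psi_a)_{a\in A}$ of $\overline{\mathbb Q}$-valued functions in $C_c^\infty(P\otimes\mathbb A_f)$, supported on vectors with $\mathfrak p$-component in $O$, such that the series*
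$$\vartheta_a(z)=\sum_{x\in P}\psi_a(x)e(Q(x)z)$$
*have no common zero on $\mathfrak h$.*

*Proof.* Choose $x_0\in P$ and an $\mathcal O_F$-lattice $\Lambda$ with $x_0+\Lambda_{\mathfrak p}\subset O$. Choose an integer $m\ge2$ prime to $\mathfrak p$. Take the functions supported on a coset $x_0+\lambda+\Lambda$, with $\lambda\in m^{-1}\Lambda/\Lambda$, and given there by a character of $\Lambda/m\Lambda$.

For fixed $z$, their theta series are, up to nonzero factors, the values at one point of all the Riemann theta functions with characteristics in $m^{-1}\mathbb Z^{2g}/\mathbb Z^{2g}$. These have no common zero, by Lefschetz's theorem [Mu, Ch. II, §1]. ∎

Thus the sets $X_a=\{\vartheta_a\ne0\}$ form a Zariski open cover of $X$ over $\overline{\mathbb Q}$.

## 3. The periods in degree one

**Theorem 3.1.** *There are a basis $u_1,\dots,u_g$ of $U_\chi$ and numbers $\kappa_\tau\in\overline{\mathbb Q}^\times$ such that $p_{\{\tau\},m}=\kappa_\tau\log_\tau u_m$ for all $\tau$ and $m$. In particular, $\delta_1^g\sim R(\chi)$.*

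Let $\mathcal E$ be the $\chi$-eigenspace of $H^\times\otimes\overline{\mathbb Q}$, written additively. Let $\mathcal E_{\mathfrak p}$ be the subspace on which all valuations above $\mathfrak p$ vanish. Then $\bigcap_{\mathfrak p}\mathcal E_{\mathfrak p}=U_\chi$.

**Lemma 3.2.** *Each map $\log_\tau:\mathcal E\to\mathbb C$ is injective.*

*Proof.* Let $\bar u$ denote the image of $u$ under the complex conjugation defined by $\iota_\tau$. Then $u+\bar u$ is a $\overline{\mathbb Q}$-combination of positive real algebraic numbers, and its logarithm is $2\log_\tau u$. If this vanishes, Baker's theorem [Ba, Theorem 2.1] gives $u+\bar u=0$. But $\bar u$ lies in the $\chi^{-1}$-eigenspace, and $\chi^{-1}\ne\chi$. So $u=0$. ∎

### 3.1. Shimura curves

Choose $n_\tau\in F^\times$ with $I(n_\tau)=\{\tau\}$, such that all the ratios $n_\tau/n_{\tau'}$ are local norms from $K$ at every finite place. Write $N_\tau$ and $\theta_\tau$ for $N_{n_\tau}$ and $\theta_{n_\tau}$. Identify all the $N_\tau\otimes\mathbb A_f$ with one space $N_f$, by $K$-linear isometries.

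For a totally positive $c\in F$, let $B_\tau=K\oplus K\mathbf j$ be the quaternion algebra with $\mathbf j^2=-n_\tau/c$. It is split at $\tau$ and at no other real place. Its trace zero subspace, with the form $Q=c\operatorname{Nrd}$, is
$$V_\tau=P\perp N_\tau .$$
Here $P$ is the totally positive line of trace zero elements of $K$. The finite adelic algebra $\mathbb B$ and the space $V_f$ do not depend on $\tau$. Put $G=\mathbb B^\times/\mathbb A_f^\times=\mathrm{SO}(V_f)$.

There is one tower of smooth projective curves $C_U$ over $F$, with an $F$-rational action of $G$, such that for every $\tau$
$$(C_U\otimes_\tau\mathbb C)(\mathbb C)=B_\tau^\times\backslash(\mathbb C\smallsetminus\mathbb R)\times G/U$$
equivariantly [YZZ2, §3.1]. We view $w\in\mathbb C\smallsetminus\mathbb R$ as an oriented negative plane in $V_\tau\otimes_\tau\mathbb R$, and we take $U$ neat.

We need to describe the special divisors independently of $\tau$. Let $x\in V_f$ with $Q(x)\in F$ totally positive. Then
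$$1+x\text{ fixes the point }[w,h]\text{ of the tower}\iff hxh^{-1}\in V_\tau\text{ and }hxh^{-1}\perp w.\tag{3.1}$$
Indeed, the left side says that $a\,h(1+x)h^{-1}$ lies in $B_\tau^\times$ and fixes $w$, for some $a\in\mathbb A_f^\times$. Taking traces gives $a\in F^\times$, and (3.1) follows.

Let $\Phi\in C_c^\infty(V_f)^U$ be $\overline{\mathbb Q}$-valued, and let $t\gg0$. By (3.1), Kudla's divisor $Z(t,\Phi)$ has multiplicity
$$\sum_{Q(x)=t,\ \ q(1+x)=q}\Phi(x)$$
at the image of a point $q$ of the tower. So it is one $F$-rational divisor with coefficients in $\overline{\mathbb Q}$, the same in every uniformization.

Fix a point $p$ of the tower that is fixed by $K^\times$. By (3.1) and the Skolem–Noether theorem, $\iota_\tau(p)=[w_\tau,s_\tau]$. Here $w_\tau$ is the plane $N_\tau\otimes_\tau\mathbb R$ with some orientation, and $s_\tau\in T(\mathbb A_f)$. Define a divisor on $C_{U,\overline F}$ by
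$$D=\int_{T(F)\backslash T(\mathbb A_f)}\chi(s)[ps]\,ds.$$
The torus permutes the geometric components through a group of exponent two. Since $\chi^2\ne1$, the divisor $D$ has degree zero on each component.

Let $\Psi\in F(C_U)^\times\otimes\overline{\mathbb Q}$ have divisor disjoint from $D$. By Shimura reciprocity, $\Psi(D)$ lies in the eigenspace of $H^\times\otimes\overline{\mathbb Q}$ for $\chi$ or $\chi^{-1}$, the choice being independent of $\Psi$. After replacing $p$ by a Galois conjugate over $F$, we may assume that $\Psi(D)\in\mathcal E$.

### 3.2. A Čech cocycle

Take a $\overline{\mathbb Q}$-valued $\varphi\in C_c^\infty(N_f)$ with $\varphi(0)=0$, and a family $(\psi_a)$ as in Lemma 2.2. Put $Z_a(t)=Z(t,\psi_a\otimes\varphi)$. These divisors are disjoint from $D$, because the rational vectors orthogonal to $w_\tau$ lie in $P$.

By the modularity theorem of Yuan, Zhang and Zhang [YZZ1], the series $\sum_{t\gg0}[Z_a(t)]e(tz)$ is a modular form of weight $3/2$ with values in $\operatorname{Pic}(C_U)\otimes\mathbb C$. There is no constant term, since $\varphi(0)=0$. In particular, the classes $[Z_a(t)]$ span a finite-dimensional $\overline{\mathbb Q}$-space.

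Choose divisors $Z^{(1)},\dots,Z^{(r)}$ *among the $Z_a(t)$* whose classes form a basis of this space. Then
$$Z_a(t)=\sum_kc_{a,k}(t)Z^{(k)}+\operatorname{div}\Psi_{a,t},\qquad\Psi_{a,t}\in F(C_U)^\times\otimes\overline{\mathbb Q},\tag{3.2}$$
and each series $\sum_tc_{a,k}(t)e(tz)$ is a modular form of weight $3/2$. Let $\mathcal E_0\subset\mathcal E$ be the span of the values $\Psi_{a,t}(D)$.

**Proposition 3.3.** *There is a class $u\in\mathbf H^1(\overline{\mathbb Q})\otimes\mathcal E_0$ such that, for every $\tau$,*
$$\log_\tau u\in\overline{\mathbb Q}^\times\cdot[\omega(\theta_\tau(\varphi))].$$

*Proof.* Form the series
$$b_a=\sum_t\Psi_{a,t}(D)\,e(tz),\qquad W_{aa'}=b_a\vartheta_{a'}-b_{a'}\vartheta_a,$$
whose coefficients lie in $\mathcal E_0$.

Fix $\tau$. Let $g_D$ be a Green function on $(C_U\otimes_\tau\mathbb C)(\mathbb C)$ with $dd^cg_D+\delta_D=0$. Then $g_D(\operatorname{div}\Psi)=-2\log_\tau\Psi(D)$.

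For $t\ne0$, Kudla's Green function is
$$\Xi_{a,t}([w,h])=\sum_{x\in V_\tau,\ Q(x)=t}(\psi_a\otimes\varphi)(h^{-1}\cdot x)\,E_1(4\pi y_\tau|Q(x_w)|),$$
where $x_w$ is the projection of $x$ to $w$. By [Ku, §11], the current $dd^c\Xi_{a,t}+\delta_{Z_a(t)}$ is the coefficient of $e(tz)$ in the Kudla–Millson theta form. Here $Z_a(t)=0$ unless $t\gg0$.

That theta form is smooth, and it is modular of weight $3/2$ in $z$ [KM]. Integrating it against $g_D$ shows that
$$\sum_t\big(g_D(Z_a(t))-\Xi_{a,t}(D)\big)e(tz)\tag{3.3}$$
is a smooth modular function of weight $3/2$.

At the points of $D$, the projection $x_w$ is the $N_\tau$-component of $x$. The sum over $V_\tau=P\perp N_\tau$ therefore factors:
$$\sum_t\Xi_{a,t}(D)e(tz)=\chi(s_\tau)^{-1}\,\vartheta_a\,\widetilde\theta .$$
Here $\widetilde\theta$ is obtained from $\theta_\tau(\varphi)$ by replacing each $e(t\zeta)$ with $E_1(4\pi|t_\tau|y_\tau)e(tz)$. By (2.1), $\bar\partial\widetilde\theta=-\frac i2\omega(\theta_\tau(\varphi))$.

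Insert (3.2) in (3.3) and subtract the holomorphic modular forms contributed by the $Z^{(k)}$. We find that $\log_\tau b_a$ converges, and that
$$\log_\tau b_a+\tfrac12\chi(s_\tau)^{-1}\vartheta_a\widetilde\theta$$
is modular of weight $3/2$. Its quotient $f_a$ by $\vartheta_a$ is a smooth section of $\mathcal W$ on $X_a$. We have
$$\bar\partial f_a=-\tfrac i4\chi(s_\tau)^{-1}\omega(\theta_\tau(\varphi)),\qquad f_a-f_{a'}=\frac{\log_\tau W_{aa'}}{\vartheta_a\vartheta_{a'}}.\tag{3.4}$$

Thus $\log_\tau W_{aa'}$ is a holomorphic modular form of weight two. The space of such forms has an algebraic basis, and the coordinates in this basis are finite $\overline{\mathbb Q}$-combinations of Fourier coefficients. Lemma 3.2 now gives
$$W_{aa'}\in H^0(X_{\overline{\mathbb Q}},\mathcal W^2)\otimes\mathcal E_0.$$
Let $u$ be the class of the Čech cocycle $(W_{aa'}/\vartheta_a\vartheta_{a'})$. Its definition does not involve $\tau$. The assertion follows from (3.4), the Čech–Dolbeault comparison, and (K). ∎

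### 3.3. Integrality

**Proposition 3.4.** *For every prime $\mathfrak p$, the data $c,\varphi,(\psi_a)$ can be chosen so that $\mathcal E_0\subset\mathcal E_{\mathfrak p}$ and $\theta_\tau(\varphi)\ne0$ for all $\tau$.*

*Proof.* Choose $c$ so that $\mathbb B$ splits at $\mathfrak p$. Then $V_{\mathfrak p}$ represents every square class. By weak approximation, there is $x=x_P+x_N\in V_\tau$, with $x_N\neq0$, such that exactly one of the quadratic algebras $F_{\mathfrak p}[x]$ and $K_{\mathfrak p}$ is split. This condition on $x$ is open at $\mathfrak p$.

Let $\varphi$ be the characteristic function of a small neighbourhood of $x_N$. Apply Lemma 2.2 to a small neighbourhood $O$ of $x_P$. The coefficient of $\theta_\tau(\varphi)$ at $Q(x_N)$ is a positive multiple of $\int_{T(\mathbb A_f)}\chi(s)\varphi(s^{-1}\cdot x_N)\,ds$. This is nonzero when the neighbourhood is small. By (P2), $\theta_\tau(\varphi)\ne0$ then holds for every $\tau$.

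Pull back to the Shimura curves for $\mathbb B^\times$, with principal level $\mathfrak p^m$ at $\mathfrak p$ and sufficiently small level elsewhere. We use Carayol's regular proper models over the maximal unramified extension of $\mathcal O_{\mathfrak p}$. They have the following properties ([Ca, §§7–9], [CV, §3]).

- The transition maps and Hecke translations away from $\mathfrak p$ are finite étale.
- The Hecke action on connected components factors through the reduced norm.
- In each connected component of the special fibre, the irreducible components are indexed by $\mathbb P^1(\mathcal O_F/\mathfrak p^m)$. The maps away from $\mathfrak p$ preserve this index.
- A CM point has ordinary reduction if $\mathfrak p$ splits in its CM field, and supersingular reduction otherwise.

Let $\Psi=\Psi_{a,t}$. Fix a valuation of $\overline F$ above $\mathfrak p$, and put $v(s)=\operatorname{ord}\Psi(ps)$. By the last property and our choice of supports, the closure of $ps$ does not meet the horizontal part of $\operatorname{div}\Psi$. So $v(s)$ is the normalized intersection number of $ps$ with the vertical part.

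Choose an idele $k$ of $K$, trivial at $\mathfrak p$ and at infinity, with $\chi(k)^2\ne1$. Put $h=k/\bar k$. Then $h$ has reduced norm one and $\chi(h)\ne1$.

By the first three properties, translation by $h$ fixes every vertical divisor, after pullback to a common level away from $\mathfrak p$. Hence $v(sh)=v(s)$. It follows that
$$\operatorname{ord}\Psi(D)=\int\chi(s)v(s)\,ds=0.\qquad∎$$

### 3.4. Proof of Theorem 3.1

Fix $\tau$ and $\mathfrak p$. Consider the algebraic forms $h\in\mathcal S$ on $\mathfrak h_{\{\tau\}}$ for which
$$[\omega(h)]\in\mathbf H^1(\overline{\mathbb Q})\otimes\log_\tau\mathcal E_{\mathfrak p}.$$
They form a $\overline{\mathbb Q}$-space stable under $\mathrm{SL}_2(F)$ and under the $R_\alpha$ with $\alpha\gg0$. This space is nonzero by Propositions 3.3 and 3.4. By (P1), it contains every algebraic form of $\mathcal S$ on $\mathfrak h_{\{\tau\}}$. Therefore
$$p_{\{\tau\},m}\in\log_\tau\mathcal E_{\mathfrak p}\quad\text{for all }\tau,m,\mathfrak p.\tag{3.5}$$

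Now take one set of data from Proposition 3.4. Choose a constituent $\sigma$ of the quotient in (P2) in which $\varphi$ has a nonzero component $v$. We may take $\epsilon_{\{\tau\}}=\theta_\tau|_\sigma$.

Project the class $u$ of Proposition 3.3 by (2.3), and apply a $\overline{\mathbb Q}$-linear form on $\sigma$ that sends $v$ to $1$. We obtain an element $\sum_me_m\otimes u_m$, with $u_m\in\mathcal E$, such that $p_{\{\tau\},m}=\kappa_\tau\log_\tau u_m$ for all $\tau$.

By (3.5) and Lemma 3.2, each $u_m$ lies in every $\mathcal E_{\mathfrak p}$, and hence in $U_\chi$. The $u_m$ form a basis because the period matrix is invertible. The statement passes to every other $\sigma$ by applying some $R_\alpha$ with $\alpha\gg0$. ∎

## 4. An algebraic theta class

This section does not involve $\chi$.

### 4.1. A coherent Schwartz form

Let $V$ be a quadratic space over $F$ of signature $(n,2)$ at every real place, with $n$ even. Its domain is $\mathbb D=\prod_\tau\mathbb D_\tau$. Here $\mathbb D_\tau$ is a component of the set of isotropic lines $\mathbb Cw\subset V\otimes_\tau\mathbb C$ with $|w|^2:=-(w,\bar w)>0$.

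Let $Y$ be a quotient of $\mathbb D$ by a neat congruence subgroup. Let $\mathcal L$ be the product of the $g$ tautological line bundles. Its sections are functions homogeneous of degree $-1$ in each $w_\tau$.

The pair $(Y,\mathcal L)$ has a canonical model over $\overline{\mathbb Q}$. These models are functorial for morphisms of Shimura data, and for $\overline{\mathbb Q}$-morphisms of homogeneous bundles on the compact dual ([Ha1], [Mi, Ch. III]).

At one place, define a smooth $(0,1)$-form in the variables $(z,w)$ by
$$\mu(x)=-4\pi\,e(Q(x)z)\exp\!\Big(-4\pi y\frac{|(x,w)|^2}{|w|^2}\Big)\;\bar\partial\Big(\frac{y\,(x,\bar w)}{|w|^2}\Big).$$
Away from the divisor $(x,w)=0$, we have $\mu(x)=\bar\partial\nu(x)$, where
$$\nu(x)=\frac{e(Q(x)z)}{(x,w)}\exp\!\Big(-4\pi y\frac{|(x,w)|^2}{|w|^2}\Big).$$
So $\mu(x)$ is closed. For a $\overline{\mathbb Q}$-valued $\Phi\in C_c^\infty(V\otimes\mathbb A_f)$, put
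$$\Theta_{V,\Phi}=\sum_{x\in V}\Phi(x)\bigwedge_\tau\mu_\tau(x).$$

The exponential factors in $\mu$ form Siegel's Gaussian, whose theta series has holomorphic and antiholomorphic weights $(n/2,1)$. The coefficient of $d\bar z$ is linear in the negative part of $x$. The other coefficients are $y$ times linear forms in the positive part of $x$, because $\bar\partial(\bar w/|w|^2)$ is orthogonal to both $w$ and $\bar w$.

In both cases the theta transformation law [Bo, §4] gives total weight $(n/2,0)$. Thus, at small enough level, $\Theta_{V,\Phi}$ is a closed $(0,g)$-form of moderate growth on $X\times Y$, with values in $\mathcal W^{n/2}\boxtimes\mathcal L$.

If $V'$ is totally positive, the definition gives the seesaw identity
$$\Theta_{V\perp V',\,\Phi\otimes\psi}\big|_{\mathfrak h\times\mathbb D_V}=\Theta_{V,\Phi}\cdot\sum_{x\in V'}\psi(x)e(Q(x)z).\tag{4.1}$$

Call an analytic cohomology class *algebraic* if it comes from Zariski coherent cohomology over $\overline{\mathbb Q}$.

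**Theorem 4.1.** *For $V=(\mathrm M_2(F),\det)$, the class of $\Theta_{V,\Phi}$ in $H^g((X\times Y)^{\rm an},\mathcal W\boxtimes\mathcal L)$ is algebraic.*

### 4.2. Large orthogonal groups

In this subsection $V=\mathrm M_2(F)\perp V'$, with $V'$ totally positive and $n\ge6$. The Baily–Borel boundary of $Y$ has codimension $(n-1)g$. So (K) applies in all degrees $q\le g+1$.

**Lemma 4.2.** *$H^q(Y,\mathcal L)=0$ for $q<g$.*

*Proof.* By (K), every class is represented by a smooth closed form $\alpha$ on $Y^{\rm tor}$ with values in $\mathcal L^{\rm can}$.

*The form $\alpha$ is square integrable on $Y$.* It suffices to check this on a Siegel set. Use the associated tube coordinates. At each $\tau$, their imaginary part is $\mathbf y=(y_1,y_2,y')$, with $y'\in\mathbb R^{n-2}$ and norm $\mathbf q(\mathbf y)=y_1y_2-|y'|^2$. On the Siegel set the real parts are bounded, and there are parameters $a\ge b\ge1$ such that, at every $\tau$,
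$$y_1\asymp a,\qquad y_2\asymp b,\qquad |y'|=O(b),\qquad \mathbf q(\mathbf y)\asymp ab.$$

The Siegel set is relatively compact in the corresponding partial toroidal compactification [AMRT, Chs. II–III]. There the coordinates are exponentials of linear forms in the tube coordinates, and the standard frame of $\mathcal L$ trivializes $\mathcal L^{\rm can}$. So $\alpha$ has bounded coefficients in tube coordinates.

The frame has squared norm $\asymp(ab)^g$. Each coordinate differential has norm $O(a)$ for the invariant metric. Hence $|\alpha|^2=O(a^{4g})$.

The invariant measure has density $\prod_\tau\mathbf q(\mathbf y_\tau)^{-n}$. A dyadic range of $(a,b)$ therefore has volume $O(a^{(1-n)g}b^{-g})$. The sum of $a^{(5-n)g}b^{-g}$ over dyadic $a$ and $b$ converges, since $n\ge6$.

*There are no nonzero $L^2$ harmonic forms of degree $q<g$.* The Laplacian preserves the multidegree $(q_\tau)_\tau$. So each multihomogeneous component of a harmonic form is harmonic, and hence closed.

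For such a component, some $q_\tau$ is zero. Its coefficient functions on the group are then holomorphic at $\tau$, of scalar weight one. If nonzero, they generate a unitary lowest weight representation of $\mathrm{SO}(n,2)^0$ of scalar weight one. But the scalar weight of a unitary lowest weight representation is $0$ or at least $(n-2)/2$ [Wa]. This is impossible for $n\ge6$.

The metric is complete, so $\alpha$ is an $L^2$-limit of exact forms. It therefore pairs to zero with all closed compactly supported forms of complementary degree. Since $H^q(Y^{\rm an},\mathcal L)$ is finite-dimensional, it is Hausdorff. Serre duality now gives $[\alpha]=0$. ∎

By the Künneth formula, for every Zariski open $X'\subset X$,
$$H^q(X'\times Y,\mathcal W^k\boxtimes\mathcal L)=\begin{cases}0,&q<g,\\ H^0(X',\mathcal W^k)\otimes H^g(Y,\mathcal L),&q=g.\end{cases}\tag{4.2}$$
This holds both algebraically and analytically. The analytic formula applies because the Dolbeault complex of $Y$ consists of nuclear Fréchet spaces and has finite-dimensional cohomology through degree $g+1$. In particular, the algebraic group in (4.2) injects into the analytic one.

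**Lemma 4.3.** *For these $V$, the class of $\Theta_{V,\Phi}$ is algebraic.*

*Proof.* By (4.2), the class is a holomorphic Hilbert modular form with values in $H^g(Y,\mathcal L)$. Its value at $z$ is the class of the restriction to $\{z\}\times Y$.

By Koecher's principle, its nonconstant Fourier coefficients are indexed by $t\gg0$. It suffices to show that these are $\overline{\mathbb Q}$-rational. The constant term is then rational too, since $\operatorname{Aut}(\mathbb C/\overline{\mathbb Q})$ acts on modular forms through their coefficients and no nonzero constant has positive weight.

Fix $z$, and let $Q(x)=t\gg0$. As currents on $\mathbb D_\tau$,
$$\bar\partial\nu_\tau(x)=\mu_\tau(x)+e(t_\tau z_\tau)\,\bar\partial\frac1{(x,w_\tau)}.$$
Apply this at one place at a time, and sum over $x$. The resulting primitives converge as currents, because on compact sets they have Gaussian decay in $x$. So the $t$-th coefficient is represented, up to sign, by
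$$\sum_{Q(x)=t}\Phi(x)\bigwedge_\tau\bar\partial\frac1{(x,w_\tau)}.\tag{4.3}$$

This sum involves finitely many orbits of vectors $x$. For each, the equations $(x,w_\tau)=0$ define a special cycle $Z_x\to Y$. It is a finite unramified morphism of smooth varieties over $\overline{\mathbb Q}$, of codimension $g$.

Let $\mathcal N$ be its normal bundle. The differentials of the functions $(x,w_\tau)$ trivialize $\mathcal L\otimes\det\mathcal N$. This trivialization comes from a $\overline{\mathbb Q}$-morphism of homogeneous bundles on the compact dual of $Z_x$, so it is defined over $\overline{\mathbb Q}$.

The contribution of the orbit to (4.3) is the residue current that represents, up to sign, the image of the trivializing section under the Gysin map
$$H^0(Z_x,\mathcal L\otimes\det\mathcal N)\to H^g(Y,\mathcal L).$$
Its class is therefore $\overline{\mathbb Q}$-rational. ∎

### 4.3. Proof of Theorem 4.1

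Take any $P$ and $(\psi_a)_{a\in A}$ as in Lemma 2.2. For $S\subset A$, put
$$V_S=\mathrm M_2(F)\perp\bigoplus_{a\in S}P^{\oplus4},\qquad\Phi_S=\Phi\otimes\bigotimes_{a\in S}\psi_a^{\otimes4},\qquad X_S=\bigcap_{a\in S}X_a .$$
Choose a small congruence subgroup of $\mathrm{SO}(V_A)$ and intersect it with each $\mathrm{SO}(V_S)$. This gives varieties $Y_S$ and compatible morphisms $Y_S\to Y_{S'}$ over $\overline{\mathbb Q}$, for $S\subset S'$. Passing to a finite étale cover does not affect the assertion, by the trace map, so we may assume $Y=Y_\emptyset$.

On $X_S\times Y_S$, consider the closed $\mathcal W\boxtimes\mathcal L$-valued form
$$c_S=\Theta_{V_S,\Phi_S}\Big/\prod_{a\in S}\vartheta_a^4 .$$
By (4.1), $c_{S'}$ and $c_S$ agree *as forms* on $X_{S'}\times Y_S$. By Lemma 4.3, the class of $c_S$ is algebraic when $S\ne\emptyset$.

Define a semi-simplicial variety over $\overline{\mathbb Q}$ by
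$$\mathcal Y_r=\coprod_{\emptyset\ne S_0\subsetneq\dots\subsetneq S_r}X_{S_r}\times Y_{S_0}.$$
The face maps omit one term of the chain. We take all cohomology with coefficients in $\mathcal W\boxtimes\mathcal L$. The family $(c_S)_{S\ne\emptyset}$ is a cocycle in the total Dolbeault complex, so it defines a class $c\in H^g(\mathcal Y_\bullet^{\rm an})$.

By (4.2), the spectral sequence $E_1^{r,q}=H^q(\mathcal Y_r)$ vanishes for $q<g$. Hence, both algebraically and analytically,
$$H^g(\mathcal Y_\bullet)=\ker\big(H^g(\mathcal Y_0)\to H^g(\mathcal Y_1)\big).$$
The image of $c$ in $H^g(\mathcal Y_0^{\rm an})$ has a preimage over $\overline{\mathbb Q}$. This preimage lies in the kernel, because $H^g(\mathcal Y_1)$ injects into $H^g(\mathcal Y_1^{\rm an})$. So $c$ is algebraic.

Finally, pull $c$ back to the semi-simplicial variety with terms $\coprod X_{S_r}\times Y_\emptyset$. This is the barycentric subdivision of the Čech nerve of the open cover $(X_a\times Y_\emptyset)_a$, so it computes the cohomology of $X\times Y_\emptyset$. Every $c_S$ restricts to $c_\emptyset=\Theta_{V,\Phi}$. The pullback of $c$ is thus the class of $\Theta_{V,\Phi}$, which is therefore algebraic. ∎

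## 5. Multiplicativity of the periods

**Theorem 5.1.** *There is a constant $C_F\ne0$, depending only on $F$, such that*
$$\delta_{j_0}\delta_{j_1}\delta_{j_2}\sim C_F\,\Omega$$
*whenever $j_0+j_1+j_2=g$ and $0\le j_0,j_1,j_2\le g-2$.*

### 5.1. The kernel on $X^3$

Let $V=\mathrm M_2(F)$. At each place, parametrize the domain by $w=\left(\begin{smallmatrix}1&-z_2\\-z_1&z_1z_2\end{smallmatrix}\right)$. Then $|w|^2=4y_1y_2$. For $x=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$,
$$(x,w)=\ell_x(z_1,z_2):=az_1z_2+bz_1+cz_2+d .$$

This gives a map $X^2\to Y$, under which $\mathcal L$ pulls back to $\mathcal W\boxtimes\mathcal W$. All global functions on $X^2$ are constant. So the two $\overline{\mathbb Q}$-models of this bundle differ by a scalar, which is independent of the level.

Let $\Theta_\Phi$ be the pullback of $\Theta_{V,\Phi}$ to $X^3$, with variables $(z_0,z_1,z_2)$. By Theorem 4.1, its class is algebraic up to a constant depending only on $F$.

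At one place, differentiation gives
$$\bar\partial\frac{y_0\,\ell_x(\bar z_1,\bar z_2)}{4y_1y_2}=\frac{iy_0}{8y_1y_2}\Big(\ell_x(\bar z_1,\bar z_2)\frac{d\bar z_0}{y_0}-\ell_x(z_1,\bar z_2)\frac{d\bar z_1}{y_1}-\ell_x(\bar z_1,z_2)\frac{d\bar z_2}{y_2}\Big).$$
We also have $|\ell_x(z_1,\bar z_2)|^2-|\ell_x(z_1,z_2)|^2=4y_1y_2\det x$.

For $\zeta_0,\zeta_1,\zeta_2\in\mathbb C\smallsetminus\mathbb R$, put $\lambda=|\operatorname{Im}\zeta_0/(\operatorname{Im}\zeta_1\operatorname{Im}\zeta_2)|$ and
$$k(x;\zeta)=\lambda\,\ell_x(\bar\zeta_1,\bar\zeta_2)\exp\!\Big(2\pi i\det(x)\operatorname{Re}\zeta_0-\frac{\pi\lambda}2\big(|\ell_x(\zeta_1,\zeta_2)|^2+|\ell_x(\zeta_1,\bar\zeta_2)|^2\big)\Big).$$
Let $\mathcal K_\Phi=\sum_x\Phi(x)\prod_\tau k(x_\tau;\zeta_\tau)$. The two identities above give
$$\Theta_\Phi=\Big(\frac{\pi i}2\Big)^g\sum_{I_0\sqcup I_1\sqcup I_2=\Sigma}\pm\,\mathcal K_\Phi(z_0^{I_0},z_1^{I_1},z_2^{I_2})\bigwedge_{r=0}^2\bigwedge_{\tau\in I_r}\frac{d\bar z_{r,\tau}}{y_{r,\tau}}.\tag{5.1}$$

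For $\alpha_1,\alpha_2\in F^\times$ and $x'=\operatorname{diag}(\alpha_1,1)\,x\operatorname{diag}(\alpha_2,1)$, direct substitution gives
$$k(x;\alpha_1\alpha_2\zeta_0,\alpha_1\zeta_1,\alpha_2\zeta_2)=k(x';\zeta_0,\zeta_1,\zeta_2).\tag{5.2}$$
So $R_{\alpha_1\alpha_2}\otimes R_{\alpha_1}\otimes R_{\alpha_2}$ permutes the kernels $\mathcal K_\Phi$. Every component in (5.1) is obtained in this way from the component $\mathfrak h_\Sigma\times\mathfrak h\times\mathfrak h$.

**Lemma 5.2.** *Let $h_0,h_1,h_2\in\mathcal S$ be algebraic forms on $\mathfrak h_\Sigma,\mathfrak h,\mathfrak h$ respectively. Then*
$$(\mathcal K_\Phi,h_0\otimes h_1\otimes h_2)\in\overline{\mathbb Q}\,\pi^{-g}\Omega^2,$$
*and this number is nonzero for some $\Phi,h_0,h_1,h_2$.*

*Proof.* Pair with $h_2$ first, and unfold the terms with $\det x=t$. The term $x=0$ vanishes. A term of rank one is invariant under a rational unipotent subgroup acting on $\zeta_2$, so it contributes zero by cuspidality.

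For $t\ne0$, we obtain finitely many integrals over $\mathfrak h$, which we compute one place at a time. Write
$$\ell_x(\zeta_1,\zeta_2)=m(\zeta_2-\bar\xi),\qquad m=a\zeta_1+c,\qquad\bar\xi=-\frac{b\zeta_1+d}{a\zeta_1+c}.$$
Then $\operatorname{Im}\bar\xi=ty_1/|m|^2$. With respect to the hyperbolic measure in $\zeta_2$, the integrand is
$$\frac{y_0\bar m}{y_1}\;\overline{(\zeta_2-\bar\xi)h_2(\zeta_2)}\;e(tz_0)\exp\!\Big(-\pi y_0\frac{|\ell_x(\zeta_1,\zeta_2)|^2}{y_1y_2}\Big).$$

If $t>0$, the last factor is radial about $\bar\xi$. The holomorphic function $(\zeta_2-\bar\xi)h_2(\zeta_2)$ vanishes there. By the mean value property, the integral is zero.

If $t<0$, the last factor is $e^{-4\pi y_0|t|s}$, where $s=\cosh^2(\frac12\operatorname{dist}(\zeta_2,\xi))$. The radial measure is $4\pi\,ds$. By the mean value property, the integral equals
$$\frac{y_0\bar m}{y_1}\cdot\frac{-2i|t|y_1}{|m|^2}\,\overline{h_2(\xi)}\cdot\frac{e(t\bar z_0)}{y_0|t|}=-2i\,m^{-1}h_2^*(\bar\xi)\,e(t\zeta_0).$$

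The volume of $X$ is a rational multiple of $\pi^g$. Hence
$$(\mathcal K_\Phi,h_2)=\pi^{-g}\sum_{t\ll0}f_t(\zeta_1)\,e(t\zeta_0),$$
where $f_t$ is a finite $\overline{\mathbb Q}$-combination of $\mathrm{GL}_2(F)$-translates of $h_2^*$. By (P3), $f_t$ is an algebraic form in $\mathcal S$. So $(\mathcal K_\Phi,h_1\otimes h_2)$ is $\pi^{-g}\Omega$ times an algebraic weight one form on $\mathfrak h_\Sigma$.

This form is a theta lift from $\mathrm{SO}(2,2)$. By Shimizu's theorem [Sz], it belongs to the same $L$-packet as $h_1$ and $h_2$. It therefore lies in $\mathcal S$. Pairing it with $h_0$ proves the first assertion.

For the second assertion, take $h_2\ne0$ and $x$ with $t=\det x\ll0$. Let $\Phi$ be the characteristic function of a small neighbourhood of $x$. All the translates occurring in $f_t$ are then equal, so $f_t\neq0$. Take $h_1=f_t$, and let $h_0$ be the resulting nonzero algebraic form. ∎

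### 5.2. A lemma from invariant theory

Fix $j_0,j_1,j_2$ with sum $g$. Below, a *partition* means a decomposition $\Sigma=I_0\sqcup I_1\sqcup I_2$ with $|I_r|=j_r$. Let $E_r$ be the vector space with basis $(v_I)_{|I|=j_r}$.

**Lemma 5.3.** *Let $\mathbf t=\sum t_{I_0I_1I_2}\,v_{I_0}\otimes v_{I_1}\otimes v_{I_2}$, where the sum is over all partitions and every coefficient is nonzero. There is a homogeneous polynomial $f$ of positive degree with rational coefficients, invariant under $\prod_r\mathrm{SL}(E_r)$, such that $f(\mathbf t)\ne0$.*

*Proof.* Make the given bases orthonormal. On the orbit of $\mathbf t$ under the positive diagonal matrices of determinant one, the squared norm is
$$\sum|t_{I_0I_1I_2}|^2\exp(a_{I_0}+b_{I_1}+c_{I_2}),\qquad\sum a_I=\sum b_I=\sum c_I=0.$$
The exponents add up to zero, so this function attains a minimum. Let $\mathbf t'$ be a tensor at which it does so.

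For each $r$, contract $\mathbf t'$ with its conjugate over the other two factors. The resulting Hermitian matrix on $E_r$ is diagonal, because two parts of a partition determine the third. Its diagonal entries are equal, by minimality.

So $\mathbf t'$ is a critical point of the norm on its orbit under the whole group. By Kempf–Ness [KN], this orbit is closed, and invariant polynomials separate it from $0$. The invariant ring is graded and defined over $\mathbb Q$. ∎

### 5.3. Proof of Theorem 5.1

Fix one partition $(I_0,I_1,I_2)$. By Lemma 5.2 and (5.2), there are constituents $\sigma_r$ on $\mathfrak h_{I_r}$ such that some $\mathcal K_\Phi$ has nonzero orthogonal projection to $\bigotimes_r\epsilon_{I_r}(\sigma_r)$.

The same isomorphism classes $\sigma_r$ work for every other partition $(I_0',I_1',I_2')$. Indeed, by (P4) there are $\alpha_1,\alpha_2\in\Delta$ with $\alpha_r$ negative exactly on the symmetric difference of $I_r$ and $I_r'$. Then $\alpha_1\alpha_2\in\Delta$ is negative exactly on the symmetric difference of $I_0$ and $I_0'$, and (5.2) applies.

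By Lemma 5.2 and the definition of $\Omega$, each projection is $\pi^{-g}\Omega^{-1}$ times a $\overline{\mathbb Q}$-rational vector of $\sigma_0\otimes\sigma_1\otimes\sigma_2$. Each depends linearly on $\Phi$, and there are finitely many partitions. So we can choose one $\Phi$, and one $\overline{\mathbb Q}$-linear form on $\sigma_0\otimes\sigma_1\otimes\sigma_2$, such that the form is nonzero on all these vectors.

Take the $(j_0,j_1,j_2)$ Künneth component of the algebraic class given by Theorem 4.1. Project it by (2.3), and apply the chosen linear form. The result is a $\overline{\mathbb Q}$-rational element of $M_{j_0}\otimes M_{j_1}\otimes M_{j_2}$. By Lemma 2.1 and (5.1), it equals
$$(C_F\Omega)^{-1}\sum t_{I_0I_1I_2}\,\omega_{I_0}\otimes\omega_{I_1}\otimes\omega_{I_2},\qquad t_{I_0I_1I_2}\in\overline{\mathbb Q}^\times,$$
where $C_F$ depends only on $F$.

Let $f$ be given by Lemma 5.3, and let $d$ be its degree. Evaluate $f$ on the coordinates of this element in the rational bases $(e_m)$. The value is algebraic.

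Each period matrix is a representative of $\delta_{j_r}$ times a matrix of determinant one. By invariance, the value is therefore
$$\big((C_F\Omega)^{-1}\delta_{j_0}\delta_{j_1}\delta_{j_2}\big)^d\,f(\mathbf t).$$
Since $f(\mathbf t)\in\overline{\mathbb Q}^\times$, the theorem follows. ∎

## 6. Proof of Theorem A

Let $\mathcal A(\chi)$ be the class of $L^*(0,\chi)/R(\chi)$ in $\mathbb C^\times/\overline{\mathbb Q}^\times$. This invariant is defined for all Artin characters. It is multiplicative in direct sums, invariant under induction and inflation, and trivial on rational-valued characters [Ta, Chs. I–II]. In particular, the theorem holds when $\chi^2=1$.

**The case $g\ge3$.** Suppose $\chi^2\neq1$. For $1\le j\le g-3$, apply Theorem 5.1 to the triples $(0,j+1,g-j-1)$ and $(1,j,g-j-1)$. Since $\delta_0\sim1$, we obtain $\delta_{j+1}\sim\delta_1\delta_j$. Hence $\delta_{g-2}\sim\delta_1^{g-2}$.

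The triple $(1,1,g-2)$, together with Theorem 3.1 and (2.2), now gives
$$R(\chi)\sim\delta_1^g\sim C_F\,\Omega\sim C_FC_K\,L^*(0,\chi).$$
So $\mathcal A(\chi)$ is the same for all ring class characters of $K$ of order greater than two.

The Galois conjugates of $\chi$ are such characters, and their sum is rational-valued. A positive power of $\mathcal A(\chi)$ is therefore trivial. Since $\mathbb C^\times/\overline{\mathbb Q}^\times$ is torsion-free, $\mathcal A(\chi)=1$.

**The case $g\le2$.** Choose a totally real biquadratic extension $F'/F$, with quadratic subextensions $F_1,F_2,F_3$. Let $\chi'$ and $\chi_i$ be the compositions of $\chi$ with the norms from $KF'$ and $KF_i$. They are ring class characters of these CM fields. The Brauer relation for the Klein four-group gives
$$\mathcal A(\chi)^2\,\mathcal A(\chi')=\mathcal A(\chi_1)\,\mathcal A(\chi_2)\,\mathcal A(\chi_3).$$
For $g=2$, the fields $F_i$ and $F'$ have degree at least four, so $\mathcal A(\chi)=1$. The same relation then gives the case $g=1$. ∎
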